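\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,url}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sL}{\mathcal L}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{The Betti moduli space over one number ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

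\begin{abstract}
If a normal quasi-projective variety carries infinitely many irreducible complex local systems of given rank, torsion determinant and quasi-unipotent monodromies at infinity, then it carries infinitely many over the ring of integers of a single number field. More generally, for any reductive group, a general integral point of a positive dimensional component of the Betti moduli space lies on an image of $\G_m$ with infinitely many points over one number ring, and integral points are Zariski dense. The proof does not use the Langlands program. It deforms an unbounded $\ell$-adic representation over $K[q^{\pm1}]$ by twisting it along a foliation transverse to its pluriharmonic norm.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a connected normal quasi-projective complex variety with topological fundamental group $\Gamma$. We choose a resolution $X'\to X$ and a smooth projective $\bar X'\supset X'$ with strict normal crossings boundary $\bigcup D_i$. A small loop around $D_i$ defines, up to conjugation, an element $\gamma_i\in\Gamma$. Let $\sL$ be a rank one local system of finite order on $X$, and let $T_i\subset\GL_r(\C)$ be quasi-unipotent conjugacy classes.

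\begin{thm}[Integrality over one number ring]\label{thm:main}
Suppose that $X$ carries one (resp.\ infinitely many pairwise non-isomorphic) irreducible complex local systems of rank $r$ with determinant $\sL$ and monodromies in $T_i$ at infinity. Then there is a number field $L\subset\C$ such that $X$ carries one (resp.\ infinitely many) local systems of free $\sO_L$-modules which, over $\C$,
\begin{itemize}
\item[1)] have rank $r$, are irreducible and are pairwise non-isomorphic,
\item[2)] have determinant $\sL$,
\item[3)] have monodromies in $T_i$ at infinity.
\end{itemize}
\end{thm}

For smooth $X$, de Jong and Esnault \cite[Theorems~1.1 and~1.4]{dJE24} obtain such local systems over $\bar\Z_\ell$, one prime $\ell$ at a time, and with 3) only up to semi-simplification. (Theirs are moreover arithmetic modulo some prime, a property which we do not address.) The main point of Theorem~\ref{thm:main} is that one field $L$ serves for infinitely many local systems. This is much more than having infinitely many $\bar\Z$-points: an affine curve of positive genus may have these, but by Siegel's theorem it has only finitely many points over each $\sO_L$.

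\medskip
Theorem~\ref{thm:main} is a case of a statement on all components of the moduli space. Let $G\subset\GL_r$ be a reductive group over $\bar\Q$, possibly disconnected. Let now $T_i\subset G$ be conjugacy classes whose eigenvalues are arbitrary units of $\bar\Z$. The points of the affine variety $M_B(X,G)=\Hom(\Gamma,G)/\!/G$ are the classes of semi-simple representations $\rho$. Those with $\rho(\gamma_i)\in T_i$ form a constructible subset $M_B(X,G,T_i)$.

We call a point \emph{integral} if the characteristic polynomials of all $\rho(\gamma)$ have coefficients in $\bar\Z$. We say that it is \emph{defined over $\sO_L$} if it is the class of a semi-simple $\rho:\Gamma\to G(L)$ which takes values in $\GL_r(\sO_L)$ in some basis of $L^r$. Every integral point is defined over some $\sO_L$ \cite{Bas80}.

\begin{thm}\label{thm:comp}
Let $Z$ be an irreducible component of the closure of $M_B(X,G,T_i)$.
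\begin{itemize}
\item[1)] The integral points are Zariski dense in $Z$.
\item[2)] Let $f$ be a non-constant regular function on $Z$. There is a dense open $Z_f\subset Z$ such that every $z\in Z_f(\bar\Q)$ is the value at $q=1$ of a representation $\rho_q:\Gamma\to G(\bar\Q[q^{\pm1}])$ which defines a curve $\G_m\to Z$ along which $f$ is not constant.
\item[3)] If $z$ is integral, this curve can be chosen so that, for some number field $L$, infinitely many of its points are defined over $\sO_L$.
\end{itemize}
\end{thm}

For $\dim Z=0$, part 1) is Simpson's integrality conjecture \cite{Sim92}. See \cite{CS08} for rank two and \cite{EG18}, \cite{KP22} for the cohomologically rigid case.

Parts 2) and 3) are our main concern. They bear on the conjecture of Coccia and Litt \cite[Conjecture~1.1.1]{CL25} that the integral points over a single number field are Zariski dense in $Z$. Coccia and Litt prove it for $\SL_2$ and ${\rm PGL}_2$, and \cite{OAI26} proves it for $\SL_r$ on curves. As $Z$ is affine, the conjecture says that there is an $L$ such that every non-constant $f$ takes infinitely many values on the integral $L$-points. Theorem~\ref{thm:comp} gives this, for all $X$ and $G$, with $L$ depending on $f$. We do not prove the conjecture in general, but we do obtain the following case, in any rank.

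\begin{thm}\label{thm:surf}
Let $X$ be smooth and projective. Let $Z$ be a two-dimensional irreducible component of the moduli space of semi-simple local systems of rank $r$ and determinant $\sL$, whose general point is irreducible. Then for some number field $L$ the integral $L$-points are Zariski dense in $Z$.
\end{thm}

The obstruction of \cite[Theorem~1.3]{dJE24} becomes stronger and extends to normal varieties.

\begin{cor}[Obstruction]\label{cor:obs}
If $\Gamma$ is the fundamental group of a normal quasi-projective variety, the integral points are Zariski dense in $\Hom(\Gamma,G)/\!/G$. If the variety is projective, each positive dimensional component is uniruled by images of $\G_m$ and has infinitely many points over one number ring.
\end{cor}

All these results come from a theorem over a local field.

\begin{thm}[Laurent families]\label{thm:twist}
Let $K$ be a finite extension of $\Q_\ell$. Let $\rho:\Gamma\to\GL_r(K)$ be a semi-simple representation such that the eigenvalues of the $\rho(\gamma_i)$ have absolute value $1$, and let $H$ be the Zariski closure of its image. Let $\Omega\subset\Gamma$ be finite and let $\epsilon>0$. After a finite extension of $K$, there are a representation $\rho_q:\Gamma\to H(K[q^{\pm1}])$ and an element $u\in K^\times$ such that
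\begin{itemize}
\item[1)] $\rho_1=\rho$;
\item[2)] $\rho_q(\gamma_i)$ is conjugate to $\rho(\gamma_i)$ in $H(K[q^{\pm1}])$;
\item[3)] for $\gamma\in\Omega$, the eigenvalues of $\rho_u(\gamma)$ have absolute value at most $e^\epsilon$.
\end{itemize}
\end{thm}

Here is the idea of the proof. The local system has a pluriharmonic norm, which is locally a sum of lines growing at rates $\re\eta_i$, for holomorphic forms $\eta_i$ on a cover of $X$. For a non-real $\omega$ close to $-1$, we approximate $\re(\omega\eta_i)$ by $N^{-1}d\psi_i$, with $\psi_i$ circle valued. The function $\re\int(\eta_i-\eta_j)$ has essentially no critical points on the level sets of $\psi_i-\psi_j$. This lets us move the local splittings until the $i$-th and $j$-th summands interact only where $\psi_i$ is close to $\psi_j$. We can then twist the $i$-th summand by $q^{\psi_i}$. At $|q|=e^{1/N}$ the growth rates become approximately $\re((1+\omega)\eta_i)$, which is small.

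Pluriharmonic norms and their spectral covers go back to Gromov--Schoen \cite{GS92}, Katzarkov, Jost--Zuo and Eyssidieux \cite{Eys04}. The twist is modelled on Thurston's earthquakes and on the non-abelianization of Gaiotto--Moore--Neitzke \cite{GMN13}, which was related to harmonic maps to buildings in \cite{KNPS15}. The rational approximation is Tischler's \cite{Tis70}. The vanishing argument in Section~\ref{sec:straight} is a form of the microlocal Morse lemma \cite{KS90}.

\medskip
Section~\ref{sec:norm} describes the norm, Section~\ref{sec:psi} constructs $\psi$, and Section~\ref{sec:twist} proves Theorem~\ref{thm:twist}. The arithmetic consequences are drawn in Sections~\ref{sec:arith} and~\ref{sec:surf}. Section~\ref{sec:RQ} explains what is missing for the full conjecture.

\section{The pluriharmonic norm}\label{sec:norm}

In Sections~\ref{sec:norm} to~\ref{sec:twist} we keep the notation of Theorem~\ref{thm:twist}, and $V$ is the local system defined by $\rho$.

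\subsection{Slopes}
A \emph{norm} on a $K$-local system is a continuous family of ultrametric norms $\|\cdot\|_x$ on its stalks. It induces norms on sums, duals and tensor products, and the operator norm on $\Hom$. A normed local system \emph{has slopes} $\beta_1,\dots,\beta_k$, where the $\beta_j$ are real $1$-forms, if it has locally a flat basis $w_1,\dots,w_k$, orthogonal at every point, with $d\log\|w_j\|=\beta_j$. For a flat section $w\ne0$ along a piecewise $C^1$ path $c$ we then have
\begin{equation}\label{eq:path}
\int_c\min_j\beta_j\ \le\ \log\|w\|_{c(1)}-\log\|w\|_{c(0)}\ \le\ \int_c\max_j\beta_j .
\end{equation}

We use the following consequence of \cite[Theorems~A and~C]{DM24}, which build on \cite{GS92}, \cite{Eys04} and \cite{BDDM}.

\begin{thm}\label{thm:harm}
Assume that $H$ is connected. After a finite extension of $K$, the pull-back of $V$ to $X'$ has a norm such that
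\begin{itemize}
\item[i)] the norm is constant along every compact curve on which $V$ is trivial;
\item[ii)] on a finite \'etale Galois cover $Y$ of a dense Zariski open $X^\circ\subset X'$, it has slopes $\re\eta_1,\dots,\re\eta_r$, where the $\eta_i$ are holomorphic $1$-forms on a smooth compactification of $Y$.
\end{itemize}
\end{thm}

Indeed, we may assume that $H$ is split. Theorem~A of \cite{DM24} gives an equivariant pluriharmonic map to the enlarged building of $H$, of logarithmic energy growth. Off a proper Zariski closed subset, it locally takes values in an apartment. Compose it with an equivariant map to the building of norms on $V$ which is affine on apartments \cite{Lan00}. A harmonic map from a compact Riemann surface to a building is constant, which gives i). By Theorem~C of \cite{DM24}, the forms $\eta_i=2\partial\log\|v_i\|$ attached to the local orthogonal bases $(v_i)$ become single valued on a Galois cover, with at most logarithmic poles. The local monodromies have translation length $0$. So logarithmic growth means that punctured discs have finite energy, and there are no poles.

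Properties i) and ii) pass to sums, duals and finite \'etale direct images. For general $H$, we apply the theorem on the cover $p$ defined by $H^\circ$ and replace $V$ by $V_1\oplus V_1^\vee$, where $V_1=p_*p^*V$. This is a faithful representation of $H$ containing $V$, so it suffices to treat it. Thus we assume from now on that i) and ii) hold and that $H\subset\SL(V)$. As $H$ is reductive and $V^\vee\subset V^{\otimes(r-1)}$, the group $H$ is the stabilizer of finitely many tensors $w\in V^{\otimes k}$, with $1\le k\le m$ say \cite[Proposition~3.1]{Del82}.

\subsection{Local splittings}
Shrink $X^\circ$ so that it is also an open subset of $X$, and let $\Delta$ be the Galois group of $Y/X^\circ$. Let $\bar Y\to\bar X'$ be a smooth projective $\Delta$-equivariant compactification with strict normal crossings boundary $D$. The group $\Delta$ permutes the $\eta_i$, and we fix a compatible action on $\{1,\dots,r\}$. We put $\eta=(\eta_i)$ and $\alpha=(\alpha_i)=\re\eta$. For $y\in\bar Y$, let $\Theta_y$ be the tangent space at $y$ of the stratum of $(\bar Y,D)$ through $y$.

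Let $M$ be the real oriented blow-up of $\bar Y$ along the components of $D$. It is a compact manifold with corners, with interior $Y$. Near $x\in M$ it is the product of $([0,1)\times S^1)^k$ with a ball in $\Theta_x$; we use the same letter for $x$ and its image in $\bar Y$. The local system $V$ extends to $M$. The $\alpha_i$ are bounded, so by \eqref{eq:path} the norm extends continuously to $M$, and \eqref{eq:path} holds for paths in $M$. On an open subset of $M$, having given slopes will mean having them on the interior.

\begin{lem}\label{lem:split}
Let $W$ be a normed local system near $x\in M$ with slopes $(\alpha_i)_{i\in A}$. Partition $A$ according to the value of $\eta_i|_{\Theta_x}$. Near $x$ there is a flat orthogonal decomposition $W=\bigoplus W_I$, indexed by the parts, such that $W_I$ has slopes $(\alpha_i)_{i\in I}$. The projectors of two such decompositions satisfy $\|\pi_I\pi'_J\|_x<1$ for $I\ne J$.
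\end{lem}

\begin{proof}
Choose $\xi\in\Theta_x$ such that the numbers $\alpha_i(\xi)$ differ for different parts, and order the parts accordingly. View $\xi$ as a constant vector field on a small contractible neighbourhood, on which we identify all stalks. There the values of $\alpha_i(\xi)$ for different parts lie in intervals separated by gaps of length at least $c>0$. Lines parallel to $\xi$ through points of $Y$ stay in $Y$.

Call a decomposition \emph{good at} $y\in Y$ if it has the required properties near $y$. Goodness at $y$ is preserved under conjugation by any $h$ with $\|h-1\|_y<1$, since $h$ is then an isometry near $y$.

\emph{Comparison.} Let $\pi$ be good along $y+[-\tau,\tau]\xi$, and let $\pi'$ be good along $y'+[-\tau,\tau]\xi$. Suppose that the norms at corresponding points differ by a factor at most $e^\kappa$, with $2\kappa<c\tau$. For $I\ne J$, consider the inequality $\|\pi_I\pi'_Jw\|\le\|\pi'_Jw\|$ at $y+\tau\xi$ if $I>J$, and at $y-\tau\xi$ if $I<J$. Going back along the two segments by \eqref{eq:path} gives $\|\pi_I\pi'_J\|_y\le e^{2\kappa-c\tau}<1$. So $h=\sum\pi_I\pi'_I$ satisfies $\|h-1\|_y<1$ and $\pi=h\pi'h^{-1}$. In particular $\pi'$ is good at $y$.

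\emph{Gluing.} Consider two consecutive closed segments in the direction $\xi$, meeting at $y\in Y$. Let $\pi$ be good on the first and $\pi'$ on the second. By comparison, $\pi'=h\pi h^{-1}$ with $\|h-1\|_y<1$. Gaussian elimination with respect to $\pi$ gives $h=h_+h_-h_0$, with all three factors at distance $<1$ from $1$ at $y$. Here $h_0$ is block diagonal, $h_+-1$ has only blocks $\Hom(W_J,W_I)$ with $I>J$, and $h_--1$ has only blocks with $I<J$.

The norm of $h_+-1$ increases along the first segment, so $\pi''=h_+\pi h_+^{-1}$ is good on it. Also $\pi''=h'\pi'h'^{-1}$ with $h'=(h_+h_-)h_-^{-1}(h_+h_-)^{-1}$. With respect to $\pi'$, the endomorphism $h'-1$ has only blocks with $I<J$. So its norm decreases along the second segment, and $\pi''$ is good there too.

Good decompositions exist near each point of $Y$. By gluing, they exist along $y+[-\tau,\tau]\xi$ for a fixed $\tau>0$ and all $y\in Y$ near $x$. By comparison and continuity of the norm, one of them is good at all $y\in Y$ close enough to $x$. By continuity it is orthogonal on the boundary as well.

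Finally, for $I\neq J$ the norm of $\pi_I\pi'_J$ is at most $1$ near $x$. Unless it is zero, it is strictly monotone along $\xi$. So it is $<1$ at $x$.
\end{proof}

\subsection{Loops whose monodromy must not move}
The group $\Gamma^\circ=\pi_1(X^\circ)$ surjects onto $\Gamma$ and acts on the universal cover $\tilde M$ of $M$, lifting the action of $\Delta$.

\begin{lem}\label{lem:E}
There are a $\Delta$-stable closed algebraic subset $E\subset\bar Y$ meeting $Y$ and a finite set $\Sigma\subset\Gamma^\circ$ such that
\begin{itemize}
\item[i)] the local primitives of $\eta$ are locally constant on $E$;
\item[ii)] $\Sigma$ contains lifts of conjugates of the $\gamma_i$, and normal generators of $\ker(\Gamma^\circ\to\Gamma)$;
\item[iii)] for each $\gamma\in\Sigma$, some $y\in\tilde M$ is joined to $\gamma y$ by a piecewise $C^1$ path lying over $E$.
\end{itemize}
\end{lem}

\begin{proof}
As $X$ is normal, $U\cap X^\circ$ is connected for small conical neighbourhoods $U$ of points $x\in X$. So the kernel is normally generated by the images of the groups $\pi_1(U\cap X^\circ)$. Finitely many elements suffice, since both groups are finitely presented. The element $\gamma_i$ arises in the same way from a general point $x\in D_i$. In both cases the preimage of $U$ in $M$ retracts onto the preimage of $x$, which is a compact subanalytic set. So these elements stabilize components of the preimage of $x$ in $\tilde M$.

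Let $E$ be the preimage in $\bar Y$ of these finitely many points $x$ and of one point of $X^\circ$. Only i) remains, and only for the fibre over a point $x\in X$, as the other fibres are finite. By Theorem~\ref{thm:harm}~i), the norm is locally constant over this fibre. Let $y$ be a general point of one of its components and let $\xi$ be tangent to the fibre at $y$. Then $\xi\in\Theta_y$. By Lemma~\ref{lem:split} and \eqref{eq:path}, for $0\ne v\in V_I$ the derivative of $\log\|v\|$ along $\xi$ is $\alpha_i(\xi)$, where $i\in I$. So $\alpha$, and hence $\eta$, vanishes along the fibre.
\end{proof}

\section{A map to a torus transverse to the slopes}\label{sec:psi}

Let $\Phi$ be the finite set of linear forms $e_i-e_j$ ($i\ne j$) and $e_{i_1}+\dots+e_{i_k}$ ($1\le k\le m$) on $\R^r$. For $\lambda\in\Phi$ put
\[
Z_\lambda=\{y\in\bar Y:\ \lambda(\eta)|_{\Theta_y}=0\}.
\]
The space $\Theta_y$ is the image of the fibre of $T\bar Y(-\log D)$. So $Z_\lambda$ is the zero set of $\lambda(\eta)$ as a logarithmic form, and it is closed.

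Fix $\Delta$-invariant hermitian metrics on $T\bar Y$ and on $T\bar Y(-\log D)$. The corresponding norms of forms are written $|\cdot|$ and $|\cdot|_{\log}$. For a holomorphic germ $f$ vanishing at $y_0$, the Bochnak--\L ojasiewicz inequality \cite{BL71}, applied on each closed stratum through $y_0$, gives
\begin{equation}\label{eq:BL}
|f(y)|\le C\,{\rm dist}(y,y_0)\,\big|df|_{\Theta_y}\big|\qquad\text{for $y$ near $y_0$.}
\end{equation}
In particular the local primitives of $\lambda(\eta)$ are locally constant on $Z_\lambda$. So near $Z_\lambda$ there is a primitive $f_\lambda$ of $\lambda(\eta)$ which vanishes on $Z_\lambda$.

\begin{prop}\label{prop:psi}
Let $\epsilon'>0$. There are an integer $N\ge1$ and a constant $C_0$ with the following property. For every $S\ge1$ there is a smooth $\Delta$-equivariant map $\psi:\bar Y\to(\R/\Z)^r$ such that, for all $\lambda\in\Phi$,
\begin{itemize}
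\item[a)] $\psi=0$ on $E$, and $\lambda(\psi)=0$ on a neighbourhood of $Z_\lambda$;
\item[b)] for $y\notin Z_\lambda$ there is $\xi\in\Theta_y$ with $\lambda(\alpha)(\xi)>S\,|\lambda(d\psi)(\xi)|$;
\item[c)] $|d\psi|\le C_0$ and $|\alpha+N^{-1}d\psi|_{\log}<\epsilon'$.
\end{itemize}
\end{prop}

\begin{proof}
Condition b) says that $\lambda(\alpha+s\,d\psi)$ does not vanish on $\Theta_y$ for $|s|\le S$. So on a compact set disjoint from $Z_\lambda$, it survives any change of $d\psi$ which is small for $|\cdot|_{\log}$.

\emph{Step 1: rational periods.} Choose $\omega\in\C\setminus\R$ very close to $-1$. Cover $\bar Y$ by finitely many small convex balls $U_a$, permuted by $\Delta$. Let $f_a$ be the primitive of $\eta$ on $U_a$ vanishing at the centre. We may assume that $f_a=0$ on $E\cap U_a$ and that $\lambda(f_a)=0$ on $Z_\lambda\cap U_a$. The constants $c_{ab}=\re\omega(f_a-f_b)\in\R^r$ form a $\Delta$-invariant cocycle, with
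\[
c_{ab}=0\ \text{ if $U_a\cap U_b$ meets $E$},\qquad
\lambda(c_{ab})=0\ \text{ if $U_a\cap U_b$ meets $Z_\lambda$}.
\]
All these conditions are linear over $\Q$. Choose a rational cocycle $c'$ which satisfies them and is very close to $c$. Let $N$ be a common denominator, and let $(\theta_b)$ be an equivariant partition of unity. The functions
\[
N\Big(\re(\omega f_a)+\sum_b\theta_b\,(c'_{ab}-c_{ab})\Big)
\]
glue to a map $\psi:\bar Y\to(\R/\Z)^r$ vanishing on $E$. The form $N^{-1}d\psi$ is close to $\re(\omega\eta)$, which gives c).

On a neighbourhood of $Z_\lambda$ which does not depend on $c'$, we have $\lambda(\psi)=N\re(\omega f_\lambda)$. The forms $\re\lambda(\eta)$ and $\re\omega\lambda(\eta)$ are linearly independent on $\Theta_y$ for $y\notin Z_\lambda$. By compactness, so are $\lambda(\alpha)$ and $\lambda(d\psi)$ once $c'$ is close to $c$. Thus b) holds for every $S$. It remains to make $\lambda(\psi)$ vanish near $Z_\lambda$.

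\emph{Step 2: cut-off functions.} Identify $\R^r$ with its dual. Call \emph{flat} a subspace $F$ spanned by a non-empty subset of $\Phi$, and put $Z_F=\bigcap_{\lambda\in\Phi\cap F}Z_\lambda$. Let $\delta>0$ and let $U$ be a small neighbourhood of $Z_F$. We claim that there is a smooth $\chi_F:\bar Y\to[0,1]$, equal to $0$ near $Z_F$, with $1-\chi_F$ supported in $U$, such that
\begin{equation}\label{eq:cut}
|f_\lambda|\,|d\chi_F|\le\delta\,\big|df_\lambda|_{\Theta_y}\big|\qquad(y\in U,\ \lambda\in\Phi\cap F).
\end{equation}
Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For $y_0\in Z_F$ and small $\kappa,R>0$, the function $\vartheta(\kappa\log({\rm dist}(\cdot,y_0)/R))$ vanishes near $y_0$ and equals $1$ outside the ball of radius $R$. By \eqref{eq:BL} it satisfies \eqref{eq:cut} with $\delta/3$.

Choose finitely many such functions $t_j$ so that the interiors of their zero sets cover $Z_F$. Insert them into a mollification of $\max(0,\min(1,3\min_jt_j-1))$, a function which is $3$-Lipschitz for the sup norm. This gives $\chi_F$. By averaging, the family $(\chi_F)$ can be made $\Delta$-equivariant.

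\emph{Step 3: collapsing.} Fix $S$. Let $n$ be the number of flats, and choose $0<\delta\le1$ with $SN|\omega|^2n\delta<|\im\omega|$. We modify $\psi$ by descending induction on $k$, keeping b), the second bound in c), and $\psi|_E=0$. We also keep, near each $Z_\lambda$, a formula
\begin{equation}\label{eq:form}
\lambda(\psi)=N\chi_\lambda\re(\omega f_\lambda),
\end{equation}
where $\chi_\lambda$ is a product of cut-offs $\chi_F$ for distinct flats $F\ni\lambda$.

Where \eqref{eq:form} holds, b) is automatic. Indeed, there is a unit vector $\xi\in\Theta_y$ with $|df_\lambda(\xi)|=\big|df_\lambda|_{\Theta_y}\big|$, with $\omega\,df_\lambda(\xi)$ purely imaginary, and with $\re df_\lambda(\xi)>0$. For it,
\[
\lambda(\alpha)(\xi)=\frac{|\im\omega|}{|\omega|}\,|df_\lambda(\xi)|,\qquad
|\lambda(d\psi)(\xi)|\le N|\omega|n\delta\,|df_\lambda(\xi)|.
\]

Assume that $\lambda(\psi)=0$ near $Z_F$ whenever $\lambda\in F$ and $\dim F>k$. Let $F$ be a flat of dimension $k$. On a neighbourhood $U_F$ of $Z_F$ there is a unique $F$-valued function $\psi_F$ such that $\lambda(\psi_F)$ is the right side of \eqref{eq:form} for all $\lambda\in\Phi\cap F$. For an integral relation between these $\lambda$ holds for the right sides modulo $\Z$, and they are small. For the same reason $\psi_F=0$ on $E\cap U_F$.

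If $\lambda\notin F$, then $\psi_F$ vanishes near $Z_F\cap Z_\lambda=Z_{F+\R\lambda}$, by induction. So we can choose neighbourhoods $U_\lambda$ of $Z_\lambda$ on which \eqref{eq:form} holds, and shrink the $U_F$, in such a way that $\psi_F=0$ on $U_F\cap U_\lambda$ for $\lambda\notin F$, and $U_F\subset U_\lambda$ for $\lambda\in F$. Then $\psi_F=0$ on $U_F\cap U_{F'}$ for distinct flats $F,F'$ of dimension $k$. Take cut-offs as in Step 2 for the $U_F$, and replace $\psi$ by
\[
\psi-\sum_{\dim F=k}(1-\chi_F)\psi_F .
\]
On $U_\lambda$ this multiplies the right side of \eqref{eq:form} by the $\chi_F$ with $F\ni\lambda$. This gives the required vanishing, and b) on $U_\lambda$.

The change in $d\psi$ is $-\sum\big((1-\chi_F)d\psi_F-\psi_F\,d\chi_F\big)$. By \eqref{eq:form}, $|d\psi_F|_{\log}$ vanishes on $Z_F$. So the first term is small for $|\cdot|_{\log}$ if the support of $1-\chi_F$ is small. The second term is as small as we wish if we use \eqref{eq:cut} with a smaller $\delta$. Hence b) persists off $U_\lambda$, and so does the second bound in c).

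At each of the at most $r$ steps, $\sup|d\psi|$ is changed by at most a bounded factor and a bounded summand, independently of $S$. This gives $C_0$. The step $k=1$ gives a).
\end{proof}

\section{Proof of Theorem~\ref{thm:twist}}\label{sec:twist}

Fix $\epsilon'$, and for the moment fix $S$. Let $\psi$ be as in Proposition~\ref{prop:psi}, pulled back to $M$. We write $\langle\theta\rangle\in[0,\frac12]$ for the distance from $\theta\in\R/\Z$ to $0$.

\subsection{Straightening the splittings}\label{sec:straight}
Write $i\sim_xj$ if $\psi_i=\psi_j$ near $x$. Let $\sP_x$ be the set of germs at $x$ of flat orthogonal decompositions $V=\bigoplus V_I$, indexed by the classes of $\sim_x$, in which $V_I$ has slopes $(\alpha_i)_{i\in I}$. By merging summands, such a germ defines germs at all nearby points. So the $\sP_x$ are the stalks of a sheaf $\sP$.

By a), the classes of $\sim_x$ are unions of the parts in Lemma~\ref{lem:split}. Hence $\sP_x\neq\emptyset$, and each $\pi\in\sP_x$ can be refined to a decomposition as in that lemma, which we call \emph{fine at $x$}. Moreover, for $\pi,\pi'\in\sP_x$ we have $\max_{I\ne J}\|\pi'_I\pi_J\|_x<1$. This maximum is upper semicontinuous in $x$. So by compactness there are $\kappa>0$ and a finite $\Delta$-stable family of local sections of $\sP$, covering $M$, for which it is $<e^{-\kappa}$ on all overlaps.

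Put $d_{IJ}=\langle\psi_I-\psi_J\rangle$. For $\pi\in\sP_x$ and $t\ge0$, define a norm on $\End(V_x)$ by
\[
\|g\|_{\pi,t}=\max_{I,J}\|\pi_Ig\pi_J\|_x\,e^{t\,d_{IJ}(x)}.
\]
It is submultiplicative by the triangle inequality. Write $\pi\approx_t\pi'$ if $\pi'=h\pi h^{-1}$ for some $h$ with $\|h-1\|_{\pi,t}<e^{-\kappa}$. In that case $\|h-1\|_{\pi,\tau}<1$ for all $\tau\le t+\kappa$, and so
\begin{equation}\label{eq:same}
\|\cdot\|_{\pi,\tau}=\|\cdot\|_{\pi',\tau}\qquad(\tau\le t+\kappa).
\end{equation}
Thus $\approx_t$ is an equivalence relation, and it is an open condition on $x$. Taking $h=\sum\pi'_I\pi_I$, we see that our family of local sections defines a $\Delta$-invariant global section of $\sP/{\approx_0}$.

\begin{prop}\label{prop:straight}
Let $t\le t'\le\min(t+\kappa,S)$. Every global section of $\sP/{\approx_t}$ lifts uniquely to a global section of $\sP/{\approx_{t'}}$.
\end{prop}

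\begin{proof}
Fix the section. For a continuous function $\tau:M\to[t,t']$, let $\sN_\tau\subset\End(V)$ be the subsheaf with stalks $\{g:\|g\|_{\pi,\tau(x)}<e^{-\kappa}\}$, where $\pi$ represents the section at $x$. It is well defined by \eqref{eq:same}.

The group $1+\sN_t$ acts transitively on the germs of lifts. The stabilizer is $1+\sN_{t'}$, because the norms $\|\cdot\|_{\pi,t}$ and $\|\cdot\|_{\pi,t'}$ agree on block diagonal endomorphisms. Also $\sN_t\sN_t\subset\sN_{t'}$. So the lifts form a torsor under the abelian sheaf $\sN_t/\sN_{t'}$. It suffices to show that this sheaf has no cohomology.

Cover $M$ by finitely many coordinate boxes, on each of which the section is represented by a decomposition that is fine at the centre. By a) and b), we can choose the boxes and $c>0$ so that the following holds on each box. The $\psi_i$ agree within each part, and for parts $I\ne J$ there is a constant vector field $\xi$, along the stratum of the centre, with
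\[
(\alpha_i-\alpha_j)(\xi)\ge S\,|(d\psi_I-d\psi_J)(\xi)|+c\qquad(i\in I,\ j\in J).
\]
Take a smooth partition of unity subordinate to the boxes. Adding small multiples of its members cyclically, we get functions $t=\tau_0\le\tau_1\le\dots\le\tau_\nu=t'$. Each difference $\tau_{k}-\tau_{k-1}$ has compact support in one box, and $|d\tau_k(\xi)|<c$ for all the fields $\xi$. It is enough to treat $\sN_\tau/\sN_{\tau'}$ for two consecutive functions $\tau\le\tau'$.

This sheaf has compact support in a box. There it is the direct sum of its blocks, and the diagonal blocks vanish. For $I\neq J$, the block $\sN_\tau^{IJ}$ of $\sN_\tau$ consists of the $g\in\Hom(V_J,V_I)$ with
\[
\log\|g\|_x+\tau(x)\,d_{IJ}(x)<-\kappa .
\]
By \eqref{eq:path}, the left side increases along $\xi$. Let $[a,b]$ be a segment in the direction $\xi$, with $\tau=\tau'$ at both ends. Along it the stalks of $\sN^{IJ}_\tau$ form a decreasing family of lattices, so they take finitely many values. Hence $\sN_\tau^{IJ}|_{[a,b]}$ is a successive extension of the constant sheaf given by the stalk at $b$, and of constant sheaves on intervals $[a,b')$ extended by zero. The latter have no cohomology. So $R\Gamma([a,b],\sN^{IJ}_\tau)$ is the stalk at $b$.

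The same holds for $\tau'$, with the same stalk at $b$. So $\sN^{IJ}_\tau/\sN^{IJ}_{\tau'}$ has no cohomology on any such segment. By proper base change for the projection along $\xi$, it has none on $M$.
\end{proof}

After finitely many steps we get a global section of $\sP/{\approx_S}$, which is $\Delta$-invariant by uniqueness. If two decompositions $\pi,\pi'$ represent it at $x$, possibly after merging summands, then
\begin{equation}\label{eq:decay}
\|\pi_I\pi'_J\|_x\le e^{-S\,d_{IJ}(x)}.
\end{equation}

\subsection{Invariant tensors}
For $\Lambda=(I_1,\dots,I_k)$ put $\pi_\Lambda=\pi_{I_1}\otimes\dots\otimes\pi_{I_k}$ and $\psi_\Lambda=\sum\psi_{I_j}$.

\begin{lem}\label{lem:tensor}
Let $w$ be a global section of $V^{\otimes k}$, with $k\le m$, and let $\pi$ be as in \eqref{eq:decay}. Then
\[
\|\pi_\Lambda w\|_x\le e^{-S\langle\psi_\Lambda(x)\rangle}\max_M\|w\|.
\]
\end{lem}

\begin{proof}
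We may assume $w\ne0$. By \eqref{eq:decay}, the function $x\mapsto\max_\Lambda\|\pi_\Lambda w\|_x\,e^{S\langle\psi_\Lambda(x)\rangle}$ does not depend on $\pi$. So it is continuous on $M$. Let $x$ be a point where it is maximal. Take $\pi$ fine at $x$, and take $\Lambda$ realizing the maximum.

All slopes of the summand $\Lambda$ agree on $\Theta_x$ with $\lambda(\alpha)$, for some $\lambda\in\Phi$ such that $\lambda(\psi)=\psi_\Lambda$ near $x$. If $x\notin Z_\lambda$, then by b) and \eqref{eq:path} the function increases strictly in some direction $\xi\in\Theta_x$, which is absurd. So $x\in Z_\lambda$. Then $\psi_\Lambda(x)=0$ by a), and the maximum is at most $\|w\|_x$.
\end{proof}

\subsection{The twist}
We now work on $\tilde M$, where $V$ is a fixed vector space and $\|\rho(\gamma)v\|_{\gamma x}=\|v\|_x$. A \emph{chart} $a$ consists of an open set $U_a$, a decomposition $\pi_a$ on it as in \eqref{eq:decay}, and real lifts $\psi_{a,I}$ of the $\psi_I$ which oscillate by less than $1/(12m)$ on $U_a$. The group $\Gamma^\circ$ acts on the set of charts. For $x\in U_a$ and $s\in\R$, define a norm on $V[q^{\pm1}]$ by
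\[
\Big\|\sum v_nq^n\Big\|_{a,x,s}=\max_{I,n}\|\pi_{a,I}v_n\|_x\;e^{s(n+\psi_{a,I}(x))}.
\]
Along a path $c$ in $U_a$, the logarithm of this norm grows by at most
\[
L_s(c)=\int_c\max_i(\alpha_i+s\,d\psi_i).
\]
If $U_a\cap U_b\neq\emptyset$, put
\[
g_{ab}=\sum_{I,J}\pi_{a,I}\,\pi_{b,J}\,q^{\,n}\in\End(V)[q^{\pm1}].
\]
Here $n=n(a,I,b,J)$ is the integer nearest to $\inf_{U_a\cap U_b}(\psi_{b,J}-\psi_{a,I})$, with halves rounded up. This rule is $\Gamma^\circ$-equivariant. We have $g_{aa}=1$, and $g_{ab}=1$ at $q=1$.

The function $\delta=n+\psi_{a,I}-\psi_{b,J}$ satisfies $|\delta|\le\frac23$ on $U_a\cap U_b$, hence $d_{IJ}\ge|\delta|/2$. We measure operators at a point $x$, using the norms of the source and target charts. By \eqref{eq:decay}, the term $(I,J)$ has norm at most $e^{-(S/2-|s|)|\delta|}$. So
\begin{equation}\label{eq:g}
\|g_{ab}\|\le1\qquad(|s|\le S/2).
\end{equation}

On a triple overlap we have
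\[
g_{ab}g_{bc}-g_{ac}=\sum\pi_{a,I}\pi_{b,J}\pi_{c,J'}\,(q^{n+n'}-q^{n''}).
\]
If $n+n'\ne n''$, then $|\delta+\delta'-\delta''|\ge1$, and so $|\delta|+|\delta'|\ge\frac13$. Therefore
\begin{equation}\label{eq:cocycle}
\|g_{ab}g_{bc}-g_{ac}\|\le e^{2|s|-S/6}.
\end{equation}

Let $w\in V^{\otimes k}$ be one of the tensors defining $H$. Put $w_a=\sum_\Lambda\pi_{a,\Lambda}w\,q^{n_\Lambda}$, with integers $n_\Lambda$ such that $\delta_\Lambda=n_\Lambda+\psi_{a,\Lambda}$ satisfies $|\delta_\Lambda|\le\frac23$ on $U_a$. Expand $g_{ab}^{\otimes k}w_b-w_a$ in the same way. The coefficient of $\pi_{a,\Lambda}\pi_{b,\Lambda'}w$ vanishes unless $|\delta_1|+\dots+|\delta_k|+|\delta_{\Lambda'}|\ge\frac13$. So \eqref{eq:decay} and Lemma~\ref{lem:tensor} give
\begin{equation}\label{eq:w}
\|g_{ab}^{\otimes k}w_b-w_a\|\le e^{(m+1)|s|-S/6}\max_M\|w\|.
\end{equation}

Let $x\in\tilde M$ lie over $E$. Since $\psi(x)=0$, there are charts $a$ at $x$ with $\psi_{a,I}(x)=0$ for all $I$. We call them \emph{normalized at $x$}. For such a chart, $\|\cdot\|_{a,x,s}$ is the Gauss norm $\max_n\|v_n\|_xe^{sn}$, and $w_a=w$. For two such charts, $g_{ab}=1$.

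Let $c$ be a piecewise $C^1$ path from $x$ to $y$, both over $E$. Cover it by a chain of charts $a_0,\dots,a_\nu$, normalized at the two ends, and put
\[
P_S(c)=g_{a_\nu a_{\nu-1}}\cdots g_{a_1a_0}.
\]
Let $\|\cdot\|_s$ be the operator norm for the Gauss norms at $x$ and $y$. By \eqref{eq:g},
\begin{equation}\label{eq:P}
\log\|P_S(c)\|_s\le L_s(c)\qquad(|s|\le S/2).
\end{equation}
By c), we have $L_s(c)\le C_1(1+|s|)\,{\rm length}(c)$, with $C_1$ independent of $S$.

Now take two paths from $x$ to $y$, with covering chains. Fix a Lipschitz homotopy between the paths, and subdivide it into squares which each lie in a chart. This relates the two chains by finitely many moves, each inserting or deleting a chart at a point common to it and its two neighbours. The lengths of the intermediate paths are bounded independently of $S$. By \eqref{eq:g} and \eqref{eq:cocycle}, each move changes the product by at most
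\[
\exp\big(C_2(1+|s|)-S/6\big)
\]
in $\|\cdot\|_s$, with $C_2$ independent of $S$. The norms are ultrametric, so the total change obeys the same bound, however many moves there are. In the same way, \eqref{eq:w} bounds $P_S(c)^{\otimes k}w-w$ by an expression of this form.

\subsection{Passage to the limit}
Choose a countable $\Gamma^\circ$-stable set of points of $\tilde M$ over $E$. We take it to contain an interior point $x_0$ and the points $y$ of Lemma~\ref{lem:E}~iii). For each pair $x,y$ in this set, fix a path $c$ from $x$ to $y$, and let $S\to\infty$.

By \eqref{eq:P} with $s=0$, the coefficients of $P_S(c)$ are bounded. By \eqref{eq:P} with $s=\pm S/2$, the part of $P_S(c)$ outside a fixed finite range of degrees tends to $0$ in every Gauss norm. As $K$ is locally compact, we can pass to a subsequence along which, for all pairs, $P_S(c)$ converges to a Laurent polynomial $P(y,x)$.

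By the estimates above, the limit does not depend on the path or on the chain, and it fixes the tensors defining $H$. Hence $P(y,x)\in H(K[q^{\pm1}])$, and
\[
P(z,y)P(y,x)=P(z,x),\qquad P(\gamma y,\gamma x)=\rho(\gamma)P(y,x)\rho(\gamma)^{-1},\qquad P(y,x)|_{q=1}=1.
\]
So
\[
\rho_q(\gamma)=P(x_0,\gamma x_0)\,\rho(\gamma)
\]
is a representation of $\Gamma^\circ$ in $H(K[q^{\pm1}])$, and it satisfies 1).

Let $\gamma\in\Sigma$, and let $y$ be as in Lemma~\ref{lem:E}~iii). Both $\alpha$ and $d\psi$ vanish along a path over $E$. By \eqref{eq:P}, all Gauss norms of $P(y,\gamma y)$ are at most $1$. So $P(y,\gamma y)$ is constant in $q$, hence equal to $1$. It follows that
\[
\rho_q(\gamma)=P(x_0,y)\,\rho(\gamma)\,P(x_0,y)^{-1}.
\]
Thus $\rho_q$ factors through $\Gamma$ and satisfies 2).

For 3), lift $\Omega$ to $\Gamma^\circ$. Before choosing $\epsilon'$, fix paths in the interior of $\tilde M$ from $\gamma x_0$ to $x_0$, for $\gamma\in\Omega$. They have finite length for the logarithmic metric. So by c), for small $\epsilon'$ they satisfy $L_{1/N}\le\epsilon/2$ for all $S$. By \eqref{eq:P}, the Gauss norm of $\rho_q(\gamma)$ at $s=1/N$, relative to $\|\cdot\|_{x_0}$, is at most $e^{\epsilon/2}$. The Gauss norm is continuous in $s$. So any $u\in\bar K^\times$ with $\log|u|$ close enough to $1/N$ satisfies 3). This proves Theorem~\ref{thm:twist}.

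\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:comp}, and of Corollary~\ref{cor:obs}}\label{sec:arith}

\subsection{A curve through the generic point}\label{sec:generic}
Let $k$ be a number field over which $G$, the $T_i$ and $Z$ are defined. Let $A\subset k[Z]$ be the $\sO_k$-algebra generated by the coefficients of all characteristic polynomials. It is generated by the coefficients $a_1,\dots,a_p$ coming from a finite set $\Omega\subset\Gamma$ \cite[Proposition~2.38]{Che14}. The ring $k[Z]$ is finite over $A\otimes k$ \cite{Vin96}, \cite{Mar03}. So we can choose a finite $A$-algebra $B\subset k[Z]$ with $B\otimes k=k[Z]$.

Over a finite extension $F$ of $k(Z)$, the generic point of $Z$ is represented by a semi-simple $\rho$ with $\rho(\gamma_i)\in T_i$. Let $v$ be a finite place of $k$. The field $\bar k_v$ has infinite transcendence degree over $k$, so there is a $k$-embedding $\iota:F\to\bar k_v$. Its image lies in a local field $K$. Apply Theorem~\ref{thm:twist} to $\iota\rho$.

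The representation $\rho_q$ takes values in $H$ and specializes to one which is Zariski dense in $H$. So over $K(q)$ the Zariski closure of its image contains $H^\circ$. Thus $\rho_q$ is semi-simple over $K(q)$, and its monodromies at infinity lie in $T_i$. Hence it maps $\G_{m,K}$ to the closure of $M_B(X,G,T_i)$. The image is irreducible and contains the generic point of $Z$, so it lies in $Z$. At $q=u$ we get a point of $Z(\bar k_v)$ with
\begin{equation}\label{eq:small}
|a_j|_v\le e^{r\epsilon}\qquad(1\le j\le p).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:comp}}
Ad 1): Suppose that $\Spec B$ has empty fibre over a prime $\mathfrak p$. Then so has $\Spec A$. Hence $1=Q(a_1,\dots,a_p)$ for a polynomial $Q$ with coefficients in $\mathfrak p$. This contradicts \eqref{eq:small} for small $\epsilon$. So $\Spec B\to\Spec\sO_k$ is surjective.

It remains surjective when we remove the closure of a proper closed subset of $Z$, since this closure has fibres of dimension $<\dim Z$. By Rumely's theorem \cite{Rum86}, \cite{MB89}, a separated integral $\sO_k$-scheme of finite type which is surjective over $\sO_k$, with geometrically irreducible generic fibre, has a $\bar\Z$-point. This proves 1).

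Ad 2): For later use we allow $f$ to be any non-constant regular function on the normalization of $Z$. The curves of Section~\ref{sec:generic} lift to the normalization, since they dominate $Z$. Enlarge $k$ so that $f$ is defined over it, and fix $v$. As $f$ is integral over $A\otimes k$, we have $|f|_v\le C$ at all points satisfying \eqref{eq:small} with $\epsilon=1$. As $f$ is transcendental over $k$, we can choose $\iota$ with $|\iota f|_v>C$. Then $f$ takes different values at $q=1$ and $q=u$.

Spread $\rho_q$ out to a family $\rho_{w,q}$, parametrized by a smooth irreducible $\bar\Q$-variety $W$. The map $w\mapsto[\rho_{w,1}]$ dominates $Z$. After shrinking $W$, the following holds for all $w$: the function $f$ is non-constant on the curve $\rho_{w,q}$, and $\rho_{w,q}$ is semi-simple at $q=1$ and at all but finitely many values of $q$. Take for $Z_f$ a dense open subset of the image of $W$.

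Ad 3): Choose $L$ with infinite unit group, containing the coefficients of $\rho_q$, and such that $\rho_1$ takes values in $\GL_r(\sO_L)$ in some basis of $L^r$. Let $\gamma$ run through a finite symmetric generating set of $\Gamma$. In this basis the $\rho_q(\gamma)$ have entries in $n^{-1}\sO_L[q^{\pm1}]$, for some integer $n\ge1$. If $u\in\sO_L^\times$ and $u\equiv1\pmod n$, then $\rho_u(\gamma)-\rho_1(\gamma)$ has entries in $\sO_L$. So $\rho_u$ takes values in $\GL_r(\sO_L)$. There are infinitely many such $u$, and the map $\G_m\to Z$ has finite fibres. This proves 3).

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:obs}}
Let $n$ be the order of $\sL$, and take $G=\{g\in\GL_r:(\det g)^n=1\}$. The determinant is locally constant on $M_B(X,G)$, and irreducibility is an open condition. So there is a component $Z$ with a dense open subset $Z^\circ$ consisting of local systems as in Theorem~\ref{thm:main}. In the resp.\ case we can take $\dim Z>0$. By Theorem~\ref{thm:comp}~1), $Z^\circ$ has an integral point. In the resp.\ case, choose this point in $Z^\circ\cap Z_f$ for some non-constant $f$, and apply 3). All but finitely many points of the curve lie in $Z^\circ$. This proves Theorem~\ref{thm:main}.

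For a normal variety, the representations with quasi-unipotent monodromies at infinity are Zariski dense in $\Hom(\Gamma,G)$ \cite[Theorem~1.3]{EK23}. So the first assertion of Corollary~\ref{cor:obs} follows from Theorem~\ref{thm:comp}~1). The second follows from 2) and 3), as there is then no boundary.

\section{Proof of Theorem~\ref{thm:surf}}\label{sec:surf}

Choose a smooth projective curve $C\subset X$ such that $\pi_1(C)\to\Gamma$ is surjective. Then $Z$ is a closed subvariety of the character variety $M_B(C,r)$. Let $\sigma$ be the restriction to $Z$ of Goldman's symplectic form \cite{Gol84}. We use it to map a torus birationally to $Z$.

\emph{Step 1: outside a finite set, $Z$ is smooth and $\sigma$ is regular and non-zero.} This is the argument of Verbitsky \cite{Ver96}. Stratify $M_B(C,r)$ by the type of the decomposition into irreducibles. The strata are hyperk\"ahler manifolds \cite{Fuj91}. By Simpson's homeomorphism \cite[Theorem~7.18]{Sim94}, the local systems coming from $X$, with determinant $\sL$, form a subset which is analytic for both the Betti and the Dolbeault structure.

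The smooth points of an analytic set are the points where it is a $C^1$-submanifold. So the component $Z$ and its singular locus in the open stratum are also analytic for both structures. A subset of a stratum which is analytic for both has quaternionic tangent spaces at its smooth points. Hence it has even dimension, and the symplectic form is non-degenerate on it. So the singular and the reducible points of $Z$ are finite in number, and $\sigma$ has no zero elsewhere.

\emph{Step 2: $\sigma$ has logarithmic poles.} Let $\tilde Z\to Z$ be a resolution, and let $(\bar Z,B)$ be a strict normal crossings compactification of $\tilde Z$. After twisting by a constant character, the generic point of $Z$ gives $\rho:\pi_1(C)\to\SL_r(F)$, with $F$ finite over the function field. By its definition, $\sigma$ is the value of the cocycle
\[
(g,h)\mapsto{\rm tr}(g^{-1}dg\wedge dh\,h^{-1})\in\Omega_F^2
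\]
on $\rho_*[C]\in H_2(\SL(F),\Z)=K_2(F)$. This group is generated by symbols \cite{Mil71}. So over $F$ the form $\sigma$ is a sum of forms $d\log a\wedge d\log b$.

Therefore $\sigma$ has at most simple poles on $\bar Z$, and its residues become multiples of forms $d\log a$ on finite covers. It has no pole on $\tilde Z$. Indeed, a point of $Z$ with values in a discrete valuation ring lifts, after a finite extension, to the representation variety, where $\sigma$ is regular. Thus $R={\rm div}(\sigma)+B$ is an effective divisor in $|K_{\bar Z}+B|$.

\emph{Step 3: $K_{\bar Z}+B$ has Iitaka dimension $0$.} By Step 1, a section of $m(K_{\bar Z}+B)$ is of the form $f\sigma^m$, with $f$ regular on the normalization of $Z$. Suppose that $f$ is not constant. The proof of Theorem~\ref{thm:comp}~2) gives a smooth curve $W$ and a dominant map $W\times\G_m\to Z$ such that $f$ is non-constant on the fibres. After shrinking $W$, it lifts to $\tilde Z$ and extends to $W\times\mathbb P^1\to\bar Z$. Logarithmic pluricanonical forms then pull back to forms $\beta\otimes(d\log q)^m$, with $\beta$ a form on $W$. So $f$ is constant on the fibres, a contradiction.

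\emph{Step 4: a torus.} Run the minimal model program for $(\bar Z,B)$ \cite{KM98}. It contracts only components of $R$. By Step 3 and abundance for surfaces, it contracts all of them. We obtain a dlt pair $(Z',B')$ with ${\rm div}(\sigma)=-B'$. So $Z'$ is smooth along $B'$ and has Du Val singularities elsewhere. The map $Z'\setminus B'\dashrightarrow Z$ is defined outside a finite set, hence everywhere, as $Z$ is affine. In particular $B'\ne\emptyset$.

Let $Z''$ be the minimal resolution of $Z'$. Then $B'$ is an anticanonical divisor on $Z''$. No connected component of $B'$ is smooth, for there the residue of $\sigma$ would be a non-zero holomorphic form, contrary to Step 2. By adjunction, $B'$ is a union of cycles of rational curves. The surface $Z''$ is ruled, and such a cycle cannot lie in a fibre, so $Z''$ is rational. Then $H^1(K_{Z''})=0$, so $B'$ is connected. By \cite[Proposition~1.3]{GHK15}, the pair $(Z'',B')$ has a toric model after blowing up nodes of $B'$. So $Z''\setminus B'$ contains an open torus. We get a birational morphism $\phi:\G_m^2\to Z$ over $\bar\Q$.

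\emph{Step 5: units.} By Theorem~\ref{thm:comp}~1) and a translation, we may assume that $\phi(1,1)$ is integral. Let $L$ be a field of definition of $\phi$ with infinite unit group. The functions $a_j\circ\phi$ are Laurent polynomials over $L$ with integral values at $(1,1)$. So they have integral values at all pairs of units of $\sO_L$ congruent to $1$ modulo a suitable integer. These pairs are Zariski dense in $\G_m^2$. This proves Theorem~\ref{thm:surf}.

\section{Remarks and Questions}\label{sec:RQ}

\subsection{Potential density}
The proof of Theorem~\ref{thm:comp} gives a dominant map $W\times\G_m\to Z$, but it gives no control on the rational points of $W$. This is why the field $L$ depends on the curve, and why we fall short of the conjecture of Coccia and Litt. By Step 5 of Section~\ref{sec:surf}, the conjecture would follow from a positive answer to the next question.

\begin{question}
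Is every component $Z$ as in Theorem~\ref{thm:comp} dominated by an algebraic torus?
\end{question}

\subsection{Moving the monodromies at infinity}
In Theorem~\ref{thm:twist}, the hypothesis on the $\rho(\gamma_i)$ ensures that the forms $\eta_i$ have no poles. A version with logarithmic poles, in which the eigenvalues at infinity move with $q$, would be a way to remove the projectivity assumption from Corollary~\ref{cor:obs}.

\end{document}
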